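\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Dfm}{\mathbf{Dfm}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spa}{Spa}
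\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\fib}{fib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\begin{document}

\title[Integrality and descent of $\epsilon$-isomorphisms]{Integrality and descent of $\epsilon$-isomorphisms for analytic Lubin-Tate $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Malcic, Steingart, Venjakob and Witzelsperger constructed $\epsilon$-isomorphisms for the Lubin-Tate deformations of $L$-analytic $(\varphi_L,\Gamma_L)$-modules of rank one. They work over a large transcendental extension of $L$ and leave open both the descent to $L$ and integrality. We settle both questions, in every rank and for all families over affinoid $L$-algebras. Over the Robba ring of the Schneider-Teitelbaum character variety, the $\epsilon$-isomorphism is defined over the coefficient algebra itself. For a family of Galois representations it is, up to an explicit Gauss sum, a basis of Kato's integral fundamental line. In particular, for a Lubin-Tate deformation it comes from the Iwasawa algebra of $\Gamma_L$.
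\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kato's local $\epsilon$-conjecture \cite{Ka,FK} predicts a trivialisation of the determinant of local Galois cohomology which is integral, varies in families and interpolates $\epsilon$-constants. Nakamura \cite{Na1} extended it to $(\varphi,\Gamma)$-modules over the Robba ring. In \cite{MSVW}, Malcic, Steingart, Venjakob and Witzelsperger formulated an analogue for $L$-analytic Lubin-Tate $(\varphi_L,\Gamma_L)$-modules, where $L/\Qp$ is finite. To such a module $M$ over the Robba ring $\cR_A$ of an affinoid algebra $A$ they attach a line bundle $\Delta_A(M)$ built from analytic cohomology. For this they assume that $\det M$ is, up to a line bundle on $A$, given by a character $\delta_M\colon L^\times\to A^\times$. Their main theorem \cite[Thm.~8.6]{MSVW} treats the Lubin-Tate deformation $\Dfm(M)$ of a module $M$ of rank one over a finite extension of $L$. It gives a trivialisation of $\Delta(\Dfm(M))$ which interpolates the de Rham $\epsilon$-isomorphisms $\eps^{\dR}$.

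Two features of Kato's picture are absent from that theorem. First, the trivialisation exists only over a complete field containing $L^{ab}$, and hence a period $\Omega$ of the Lubin-Tate group. In \cite[Rem.~7.7(ii)]{MSVW} it is suggested that it might descend to $L$ once the open unit disk is replaced by the character variety $\fX$ of $o_L$. Secondly, it lives over the distribution algebra, and the introduction of \cite{MSVW} explains why no integral statement over $o_L[[\Gamma_L]]$ is apparent. We prove both refinements, with no restriction on the rank or on the family.

Put $C=\mathbb{C}_p$ and $\tau=\chi_{\cyc}\chi_{LT}^{-1}\colon G_L\to o_L^\times$, and let $u$ be the chosen generator of the Tate module of the Lubin-Tate group. Let $g_L$ be the $\epsilon$-constant of $\Ind_{G_L}^{G_{\Qp}}\mathbf 1$. Its square generates the discriminant of $L/\Qp$.

\begin{thmA}
Let $A$ be an affinoid $L$-algebra and $M$ an $L$-analytic $(\varphi_L,\Gamma_L)$-module of rank $m$ over $\cR_A$. Then the assumption on $\det M$ holds automatically, and there is a trivialisation $\eps(M)$ of $\Delta_A(M)\hat\otimes_LC$ with the following properties.
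\begin{enumerate}[(i)]
\item It is compatible with base change in $A$ and multiplicative in short exact sequences. Replacing $u$ by $bu$, with $b\in o_L^\times$, multiplies it by $\delta_M(b)$.
\item (Interpolation.) If $A\subset C$ is a finite extension of $L$ and $M$ is de Rham, then $\eps(M)=\eps^{\dR}(M)$ in $\Delta_A(M)\otimes_AC$.
\item (Galois action.) For $\sigma\in G_L$, acting on $C$, we have $\sigma(\eps(M))=\delta_M(\tau(\sigma))\,\eps(M)$.
\item (Integrality.) Let $R$ be a finite product of complete noetherian local flat $o_L$-algebras with finite residue fields. Let $T$ be a free $R$-module of rank $m$ with a continuous $G_L$-action. Then Kato's fundamental line $\Delta_R(T)$ has an $R$-basis $\eps_R(T)$ such that
\[
g_L^{\,m}\,\eps(M)=c_M(\eps_R(T))
\]
whenever $R\to A$ is continuous and $M$ is attached to $T\otimes_RA$. Here $c_M$ is the canonical comparison isomorphism \eqref{f:cM}.
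\end{enumerate}
\end{thmA}

\begin{thmB}
Twisting the Galois action by $\tau$ gives an equivalence $M\mapsto M^{\fX}$ from $L$-analytic modules over $\cR_A$ to $L$-analytic modules over $\cR_A(\fX)$. Moreover $\Delta_A(M^{\fX})\hat\otimes_LC=\Delta_A(M)\hat\otimes_LC$, and $\eps(M)$ is a basis of the $A$-module $\Delta_A(M^{\fX})$. Thus every $L$-analytic family over the character variety has an $\epsilon$-isomorphism without any extension of scalars.
\end{thmB}

For Lubin-Tate deformations this gives the following strengthening of \cite[Thm.~8.6]{MSVW}.

\begin{corC}
Let $E\subset C$ be finite over $L$ and let $M$ be an $L$-analytic module of any rank $m$ over $\cR_E$.
\begin{enumerate}[(i)]
\item $\eps(\Dfm(M))$ specialises to $\eps^{\dR}(M(\vartheta))$ whenever $M(\vartheta)$ is de Rham. If $M$ is de Rham, it is determined by these values at the characters $\vartheta$ of finite order.
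\item The $\epsilon$-isomorphism of $\Dfm(M^{\fX})$ is defined over $E$.
\item If $M$ is attached to $T[1/p]$ for an $o_E$-lattice $T$, then $g_L^m\eps(\Dfm(M))$ is the image of a basis of Kato's fundamental line of $T\otimes o_E[[\Gamma_L]]^\iota$ over the Iwasawa algebra $o_E[[\Gamma_L]]$.
\end{enumerate}
\end{corC}

Neither the character variety nor the factor $g_L$ can be dispensed with, see Remark \ref{rem:sharp}. We do not prove the duality axiom of \cite[Conj.~7.6]{MSVW}, nor uniqueness for arbitrary families. Our $\eps^{\dR}$ is that of \cite{MSVW} with the sign of one exponent of $\Omega$ corrected, see Remark \ref{rem:Omega}.

The proof rests on an exact triangle which compares analytic cohomology with Galois cohomology in families (Theorem \ref{thm:triangle}). Over a field, the comparison in degree one goes back to Berger and Fourquaux \cite{BF}, and Steingart \cite{St2} relates analytic cohomology to partial Selmer groups of $B$-pairs. See also \cite{SS} for the perfectness of analytic Iwasawa cohomology. The third term of the triangle has a canonical period. This identifies $\Delta_A(M)$, over $C$, with the fundamental line of a cyclotomic $(\varphi,\Gamma)$-module $D(M)$ of rank $[L:\Qp]m$. The integral structure comes from $D(M)$, and the Galois action comes from the period.

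Cyclotomic $\epsilon$-isomorphisms are available for trianguline modules \cite{Na1}, for twists of crystalline representations \cite{LVZ}, and in rank two \cite{Na2,RJ}. In general $D(M)$ is of none of these types, even for $m=1$, so we include a construction. Like those of Kato and Nakamura, it starts from the map $\varphi-1\colon D^{\Psi=1}\to D^{\Psi=0}$. The plan of passing through $\det D^{\Psi=0}$ in higher rank is Nakamura's \cite{Na2}. The perturbation argument describing $D^{\Psi=0}$ is taken from \cite{CC98,Co,KPX}. We only use approximate bases near the boundary of weight space, and pass to the limit in their Birkhoff factorisations. For the interpolation property we first reduce to Hodge-Tate weights zero, as Ishida and Nakamura \cite{IN} do by other means. We then combine Brauer induction with the rank one reciprocity formula of \cite{MSVW} over all finite extensions of $\Qp$.

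The paper is organised as follows. Section \ref{sec:bundles} passes from $(\varphi_L,\Gamma_L)$-modules to vector bundles, and Section \ref{sec:coh} compares their cohomology. Section \ref{sec:dR} compares fundamental lines and de Rham $\epsilon$-isomorphisms. Section \ref{sec:cyc} contains the cyclotomic construction and its integrality. The main results are proved in Section \ref{sec:main}. The Appendix contains a density lemma.

\section{Notation}

We follow the conventions of \cite{MSVW}, and our references are to its arXiv version. Put $d=[L:\Qp]$. Let $\pi$ be a uniformiser of $L$ and $q$ the order of the residue field. Let $LT$ be a Lubin-Tate group for $\pi$, with coordinate $Z$, logarithm $t_{LT}$ and invariant derivation $\partial=d/dt_{LT}$. We write $u=(u_n)$ and $L_n=L(u_n)$. We identify $\Gamma_L$ with $o_L^\times$ via $\chi_{LT}$ and put $\Gamma_n=1+\pi^no_L$. Class field theory sends uniformisers to geometric Frobenius elements. The character $x$ is the inclusion of $L^\times$, and $\delta^{\un}_\lambda$ is the unramified character with $\pi\mapsto\lambda$.

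We fix a generator of the Tate module of the Cartier dual of $LT$. It has a period $\Omega$ with $\sigma(\Omega)=\tau(\sigma)\Omega$ for $\sigma\in G_L$. Put
\[
\eta(b,Z)=\exp(\Omega\, b\,t_{LT}),\qquad \psi_u(b/\pi^n)=\eta(b,u_n)\qquad(b\in o_L).
\]
We also fix a generator $\zeta$ of $\Zp(1)$, with period $t\in\mathbf B_{\dR}^+$ and additive character $\psi_\zeta(p^{-n})=\zeta_{p^n}$. Define $a\in L^\times$ by
\[
\psi_\zeta(\Tr_{L/\Qp}b)=\psi_u(ab)\qquad(b\in L).
\]
All $\epsilon$-constants refer to the Haar measure which gives volume one to the ring of integers. In particular $g_L=\epsilon(\Ind\mathbf 1,\psi_\zeta)$. Put $\mathrm{sgn}=\det\Ind\mathbf 1$, a character of $\Qp^\times$. As $\Ind\mathbf 1$ is defined over $\mathbb{Q}$, the dependence of $\epsilon$-constants on the additive character \cite[(3.4.4)]{Ta} gives
\begin{equation}\label{f:gauss}
\sigma(g_L)=\mathrm{sgn}(\chi_{\cyc}(\sigma))\,g_L .
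\end{equation}

Let $\fX_{\Gamma_L}$ be the variety of locally $L$-analytic characters of $\Gamma_L$. Its ring of functions is the distribution algebra $D(\Gamma_L,L)$ \cite{ST}. For $n\gg0$ the algebra $D(\Gamma_n,C)$ is the ring of functions on the open unit disk in a variable $\fZ_n$. The element $\nabla=1\in\mathrm{Lie}\,\Gamma_L$ equals $\frac{\Omega}{\pi^n}\log_{LT}(\fZ_n)$ \cite[Rem.~4.3]{MSVW}. For a Fr\'echet space $V$ over $L$ we write $V_C=V\hat\otimes_LC$. Determinants are graded lines with the Koszul sign rule. Endpoints of intervals are rational.

The following period relation is well known. We include the argument because the exact constant matters.

\begin{lemma}\label{lem:period}
For the map $\theta\colon\mathbf B_{\dR}^+\to C$ we have $\theta(t/t_{LT})=a\Omega$.
\end{lemma}
\begin{proof}
Put $B_2=\mathbf B_{\dR}^+/\Fil^2$. For a $p$-divisible group $G$ over $o_C$ let $\mathbb D(G)$ be the value on $B_2$ of its rational covariant Dieudonn\'e crystal. There is a period map $\mathrm{per}\colon T_pG\to\mathbb D(G)$, functorial in $G$ (see \cite[\S3.2]{SW}). A lift of $G$ defines a projection from $\mathbb D(G)$ onto the Lie algebra of the lift. This projection is functorial modulo $\Fil^1$. It sends $\mathrm{per}((v_n)_n)$ to $\lim p^n\log(\hat v_n)$, where the $\hat v_n$ lift the $v_n$. Thus $\mathbb D(\hat{\mathbb G}_m)=B_2$ and $\mathrm{per}(\zeta)=t$.

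The module $\mathbb D(LT)$ is free of rank one over $L\otimes_{\Qp}B_2$. For the lift obtained by base change from $o_L$, the projection identifies the Lie algebra with the summand on which the two actions of $L$ agree. Let $v$ be the basis of this summand dual to $dZ$. The summand is cut out by the idempotent $\sum b_i\otimes b_i^*$, where $(b_i)$ and $(b_i^*)$ are trace-dual bases of $L/\Qp$. Hence $\sum b_i^*\,\mathrm{per}(b_iu)=t_{LT}v$. The homomorphism $\eta(1,-)\colon LT\to\hat{\mathbb G}_m$ sends $v$ to $\Omega$ modulo $\Fil^1$, and it sends $bu$ to $(\psi_u(b/p^n))_n=\zeta^{\Tr(b/a)}$. Therefore $\Omega t_{LT}=\sum b_i^*\Tr(b_i/a)\,t=t/a$ in $B_2$.
\end{proof}

\section{\texorpdfstring{$(\varphi_L,\Gamma_L)$}{(phi,Gamma)}-modules and equivariant vector bundles}\label{sec:bundles}

Let $A$ be an affinoid $L$-algebra and let $\cR_A^I$ be the ring of functions on $\{v_p(Z)\in I\}\times\Sp A$. A $(\varphi_L,\Gamma_L)$-module $M$ over $\cR_A$ comes from a finite projective $\cR_A^{(0,r]}$-module $M^r$, for small $r$. This carries an isomorphism $\varphi^*M^r\cong M^{r/q}$ and a commuting continuous semilinear action of $\Gamma_L$. It is equivalent to give the vector bundle $(M^I)_{I\subset(0,r]}$ with these structures, since $\varphi$ bounds the number of generators uniformly (cf.\ \cite[Prop.~2.2.7]{KPX}). We write $\Psi$ for the usual left inverse of $\varphi$.

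The module $M$ is $L$-analytic if, for compact $I$, every $\gamma$ close to $1$ acts on $M^I$ as $\exp(\log(\gamma)\nabla)$ for a bounded operator $\nabla$. The rank one module $\cR_A(\delta)=\cR_A\mathbf e_\delta$ is defined by $\varphi\mathbf e_\delta=\delta(\pi)\mathbf e_\delta$ and $\gamma\mathbf e_\delta=\delta(\gamma)\mathbf e_\delta$. The deformation $\Dfm(M)$ is the family over $\fX_{\Gamma_L}$ obtained by twisting $M$ with the inverse of the universal character.

Let $X$ be the adic Fargues-Fontaine curve for $C^\flat$ and $\Qp$, and put $X_A=X\times_{\Qp}\Spa A$. Let $Y$ be the locus $\pi[p^\flat]\neq0$ in $\Spa W(o_{C^\flat})_L$. Then $X_A=(Y\times_L\Spa A)/\varphi_q^{\ZZ}$. The element $Z_u\in W(o_{C^\flat})_L$ attached to $u$ defines a map from $Y$ to the open unit disk which commutes with Frobenius and with $G_L$. Let $Y^r\subset Y\times_L\Spa A$ be the preimage of the annulus $(0,r]$. Pulling back $M^r$ to $Y^r$ and descending along Frobenius gives a $G_L$-equivariant vector bundle $\cE(M)$ on $X_A$. We say that $M$ is \emph{attached} to an $A$-linear representation $V$ if $\cE(M)\cong V\otimes_A\cO_{X_A}$.

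Write $L\otimes_{\Qp}L=L\times L'$. The divisor $\infty=\Spa(C\hat\otimes_{\Qp}A)$ of $X_A$ splits accordingly as $\infty_{\id}\sqcup\infty'$. Here $\infty_{\id}=\Spa A_C$ is the divisor of $t_{LT}$. The other part is $\infty'=\Spa A'_C$ with $A'=L'\otimes_LA$, where $A$ is attached to the right copy of $L$ and $C$ to the left copy.

\begin{theorem}\label{thm:equiv}
\begin{enumerate}[(i)]
\item \textup{(\cite[Thm.~5.1.5]{EGH}, \cite[\S\S3--4]{Mi})} Let $F/\Qp$ be finite. Cyclotomic $(\varphi,\Gamma)$-modules for $F$ with coefficients in $A$ are equivalent, as an exact tensor category, to $G_F$-equivariant vector bundles $\cE$ on $X_A$. The Herr complex computes $\RG(\cE):=\RG(G_F,\RG(X_A,\cE))$.
\item \textup{(\cite[Rem.~10.3]{Be16}, \cite[Thm.~A]{Poy})} Let $A$ be a sufficiently large finite extension of $L$. Then $M\mapsto\cE(M)$ is an equivalence from $L$-analytic modules to those $G_L$-equivariant bundles whose restriction to $\infty'$ is generated by its invariants.
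\end{enumerate}
\end{theorem}

Let $D(M)$ be the cyclotomic module for $\Qp$ which corresponds to $\Ind_{G_L}^{G_{\Qp}}\cE(M)$. By Shapiro's lemma $\RG(D(M))=\RG(\cE(M))$. This complex is perfect over $A$, commutes with base change, has Euler characteristic $-dm$ and satisfies Tate duality \cite[Thms.~4.4.3, 4.4.5]{KPX}.

\begin{lemma}\label{lem:descent}
Let $S$ be an affinoid $L$-algebra and $Q$ a finite projective $S_C$-module with a semilinear $G_L$-action. Suppose that $Q$ and its dual are generated by vectors with open stabiliser. Then $Q^{G_L}$ is finite projective over $S$ and $Q=(Q^{G_L})_C$.
\end{lemma}
\begin{proof}
Choose such generators $x_i$ of $Q$ and $\lambda_j$ of the dual, and a finite Galois extension $F/L$ such that $G_F$ fixes them. By the Ax-Sen-Tate theorem the matrix $(\lambda_j(x_i))$ has entries in $S\otimes_LF$. Its image over $S_C$ is $G_F$-equivariantly isomorphic to $Q$. The map $S\otimes_LF\to S_C$ is faithfully flat, so its image over $S\otimes_LF$ is a projective module with base change $Q$. Finite Galois descent finishes the proof.
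\end{proof}

The next proof uses the Taylor series device of \cite{BC,Be16}.

\begin{lemma}\label{lem:P}
Let $M$ be $L$-analytic of rank $m$ and put $P(M)=(\cE(M)|_{\infty'})^{G_L}$.
\begin{enumerate}[(i)]
\item $P(M)$ is projective of rank $m$ over $A'$, and $\cE(M)|_{\infty'}=P(M)\otimes_{A'}A'_C$.
\item Fix a lift of $\infty'$ to $Y^r$. Every pro-$L$-analytic cocycle $\Gamma_L\to M^r$ becomes a coboundary on $G_L$ after evaluation at this lift.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluation $y\mapsto\bar y$ at the lift factors through $M^I$ for a compact $I$. The value $w\in C\otimes_LL'$ of $t_{LT}$ is a unit with $\sigma(w)=\chi_{LT}(\sigma)w$. Choose $w_0\in\bar L\otimes_LL'$ close to $w$ and put $\xi=\log(w/w_0)$. Then $\xi$ is as small as we like, and $\sigma(\xi)=\xi+\log\chi_{LT}(\sigma)$ on an open subgroup of $G_L$.

For $y\in M^I$ the series $\sum_{k\ge0}(-\xi)^k\,\overline{\nabla^ky}/k!$ therefore converges and is fixed by an open subgroup. It tends to $\bar y$ as $\xi\to0$. So such vectors generate $\cE(M)|_{\infty'}$. The same holds for the dual of $M$, and (i) follows from Lemma \ref{lem:descent}.

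Near $1$, an analytic cocycle has the form $\gamma\mapsto\sum_{k\ge1}\log(\gamma)^k\nabla^{k-1}y/k!$, where $y$ is its derivative at $1$. On an open subgroup of $G_L$ its evaluation is the coboundary of $-\sum_{k\geq1}(-\xi)^k\,\overline{\nabla^{k-1}y}/k!$. Restriction to an open subgroup is injective on $H^1$, which proves (ii).
\end{proof}

By Tate's computation of $H^*(G_L,C)$, the cohomology of $\cE(M)|_{\infty'}$ vanishes in degrees $\ge2$. In degree one we use the isomorphism
\begin{equation}\label{f:tate}
P(M)\xrightarrow{\ \cong\ }H^1(G_L,\cE(M)|_{\infty'}),\qquad v\mapsto-v\log\chi_{\cyc}.
\end{equation}

\section{Analytic cohomology and Galois cohomology}\label{sec:coh}

From now on $M$ is $L$-analytic of rank $m$. The augmentation ideal $J$ of $D(\Gamma_L,L)$ is finitely generated and projective. The complex
\[
C_{\an}(M^r)=[M^r\to\Hom_{D(\Gamma_L,L)}(J,M^r)]
\]
computes the analytic cohomology of $\Gamma_L$, and its second term is the module of pro-$L$-analytic cocycles (see \cite[\S4]{MSVW}). For small $r$ we put
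\[
\RG_{\an}(M)=\fib\bigl(C_{\an}(M^r)\xrightarrow{\varphi-1}C_{\an}(M^{r/q})\bigr).
\]
The group $H^1_{\an}(M)$ classifies $L$-analytic extensions of $\cR_A$ by $M$. Over $C$ there is also the generalised Herr complex $K_{\varphi,\fZ_n}(M_C)$ of \cite{MSVW}. Its $1$-cocycles are the pairs $(y',y)$ with $\fZ_ny'=(\varphi-1)y$.

\begin{lemma}\label{lem:perfect}
For small $r$ the complex $\RG_{\an}(M)$ is independent of $r$. It is perfect over $A$ and commutes with base change. Its base change to $A_C$ is the $\Gamma_L/\Gamma_n$-invariant part of $K_{\varphi,\fZ_n}(M_C)$.
\end{lemma}
\begin{proof}
Call the complex $K$. For small $r$ the element $\fZ_n$ is invertible on $(M_C^{r/q})^{\Psi=0}$ \cite[Lem.~4.4]{MSVW}. Also $\Psi$ is locally nilpotent on $M_C/M_C^r$. Passing through the $\Psi$-complex, we see that $K_C$ is quasi-isomorphic to the invariant part of $K_{\varphi,\fZ_n}(M_C)$. By Steingart's theorem \cite{St1}, \cite[Thm.~4.6]{MSVW}, the latter is perfect over $A_C$ and commutes with base change.

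As its cohomology is finitely generated, $K_C$ is strict. Hence so is its topological direct summand $K$, and $H^i(K_C)=H^i(K)_C$. Submodules of finite $A_C$-modules are closed, so finitely many elements of $H^i(K)$ generate $H^i(K)_C$. They then generate $H^i(K)$ over $A$. Thus $K\otimes_AA_C\to K_C$ is a quasi-isomorphism. All assertions now descend along the faithfully flat map $A\to A_C$.
\end{proof}

\begin{theorem}\label{thm:triangle}
There is an exact triangle
\[
\RG_{\an}(M)\to\RG(\cE(M))\to P(M)[-1]\xrightarrow{+1},
\]
compatible with base change and with short exact sequences. On $H^1$ the second map is restriction to $\infty'$, followed by the inverse of \eqref{f:tate}.
\end{theorem}
\begin{proof}
Put $\cE=\cE(M)$. In terms of continuous cochains, $\RG(\cE)$ is the fibre of
\[
\varphi-1\colon C^\bullet(G_L,\cE(Y^r))\to C^\bullet(G_L,\cE(Y^{r/q})).
\]
The first map of the triangle is inflation. For the second, project to $C^\bullet(G_L,\cE(Y^r))$, evaluate at a lift of $\infty'$, and pass to the truncation
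\[
[C^1/B^1\to C^2\to\cdots](G_L,\cE|_{\infty'})\simeq P(M)[-1].
\]
By Lemma \ref{lem:P}(ii) the composite is zero as a map of complexes. Moving the lift by $\varphi$ changes the second map by a homotopy, given by evaluating the other component of the fibre. By the same lemma this homotopy vanishes on $\RG_{\an}(M)$. So we obtain a canonical map from the cone of the first arrow to $P(M)[-1]$, with the stated compatibilities.

It remains to show that this map is a quasi-isomorphism. All complexes are perfect and commute with base change. We may therefore assume that $A=E$ is a large finite extension of $L$.

\emph{Step 1. The assertion is equivalent for $M$ and for $t_{LT}M$.} The module $P$ is the same for both. We have $M^r/t_{LT}=\prod_{n\ge n_0}M_n$, where $M_n$ is the fibre at $u_n$, and $\varphi$ induces $L_{n+1}\otimes_{L_n}M_n\cong M_{n+1}$. So $\varphi-1\colon M^r/t_{LT}\to M^{r/q}/t_{LT}$ is surjective with kernel $M_{n_0}$. Letting $r\to0$, we must show that
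\[
\RG_{\an}(\Gamma_L,L_\infty\otimes_{L_n}M_n)\to\RG(G_L,C\otimes_{L_n}M_n)
\]
is a quasi-isomorphism. It suffices to prove this for $\Gamma_k$ and $G_{L_k}$ with $k$ large.

After enlarging $E$, the module $M_n$ is a successive extension of $E$-lines on which $L_n$ acts through an $L$-embedding and $\Gamma_k$ acts by $\gamma\mapsto\exp(w\log\gamma)$ for some $w\in E$. The cocycles $\log\chi_{LT}$ and $\log\chi_{\cyc}$ differ by the coboundary of $\log\Omega\in C$. If $w\ne0$, both sides therefore vanish for such a line, by the theorem of Tate and Sen. If $w=0$, the cohomology of both sides is free over $L_k\otimes_{L_n}E$ on the classes $1$ and $\log\chi_{LT}$.

\emph{Step 2.} By \cite[Thm.~4.16]{MSVW}, the dual of $H^2_{\an}(t_{LT}^{-k}M)\otimes_EC$ is the subspace of elements divisible by $t_{LT}^k$ in $H^0$ of a fixed module. This $H^0$ has finite dimension, so the subspace is zero for large $k$. The same argument with Tate duality applies to the bundle $\cE(t_{LT}^{-k}M)(-\infty')$. By Step 1 we may thus assume that $H^2_{\an}(M)=0$ and $H^2(\cE(-\infty'))=0$. Then $H^2(\cE)=0$ and $H^1(\cE)\to P(M)$ is surjective.

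Finally, Theorem \ref{thm:equiv}(ii) gives $H^0_{\an}(M)=H^0(\cE)$. Applied to extensions, it gives the exactness of $0\to H^1_{\an}(M)\to H^1(\cE)\to P(M)$.
\end{proof}

\begin{corollary}\label{cor:rankone}
The functor $\cE$ is fully faithful over every $A$, and $\RG_{\an}(M)$ has Euler characteristic $-m$. If $m=1$, then $M\cong\cL\otimes_A\cR_A(\delta)$ for an invertible $A$-module $\cL$ and a unique locally $L$-analytic character $\delta$.
\end{corollary}
\begin{proof}
The first sentence follows from Theorem \ref{thm:triangle}. Let $m=1$. By Theorem \ref{thm:equiv}(i) and the classification of cyclotomic families of rank one \cite[Thm.~6.2.14]{KPX}, we have $\cE(M)\cong\cL\otimes\cE(\cR_A(\delta))$ for a unique continuous $\delta$. (A finite extension of scalars is harmless here, by uniqueness.) The Sen operator of this bundle is the derivative of $\delta$, viewed in $\Hom_{\Qp}(L,A)=A\times A'$. Its component in $A'$ vanishes by Lemma \ref{lem:P}(i), so $\delta$ is $L$-analytic. Now use full faithfulness.
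\end{proof}

\section{Fundamental lines and the de Rham \texorpdfstring{$\epsilon$}{epsilon}-isomorphism}\label{sec:dR}

\subsection{Fundamental lines}
Let $\delta_M$ be the character of $\det M$. Let $\cL(M)\subset\det M$ be the invertible $A$-module on which $\varphi$ and $\Gamma_L$ act through $\delta_M$. As in \cite[\S7.2]{MSVW} we put
\[
\Delta_A(M)={\det}_A\RG_{\an}(M)\otimes(\cL(M),m).
\]
For $L=\Qp$ and $LT=\hat{\mathbb G}_m$ this is Nakamura's fundamental line. In particular $\Delta_A(D(M))$ is defined.

An element of $\cL(M)$ extends, by Frobenius, to a section of $\det\cE(M)$ on all of $Y\times_L\Spa A$. Evaluation at the point $\theta$ identifies $\cL(M)_C$ with $\det\cE(M)|_{\infty_{\id}}$. In the same way $\cL(D(M))_C=\det(\Ind\cE(M))|_{\infty_{\id}}$.

By Lemma \ref{lem:P} and Galois descent, $\Ind(\cE(M)|_{\infty'})=C\hat\otimes_{\Qp}P(M)$. The nontrivial conjugates of $\infty_{\id}$ are disjoint from $\infty_{\id}$. Hence there is a canonical $G_L$-equivariant decomposition
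\begin{equation}\label{f:decomp}
(\Ind\cE(M))|_{\infty_{\id}}=\bigl(P(M)\otimes_AA_C\bigr)\oplus\cE(M)|_{\infty_{\id}}.
\end{equation}
Its determinant gives $\cL(D(M))_C\cong(\det_AP(M)\otimes\cL(M))_C$. Theorem \ref{thm:triangle} gives $\det\RG(D(M))\cong\det\RG_{\an}(M)\otimes(\det_AP(M))^{-1}$. Together they define an isomorphism
\begin{equation}\label{f:cM}
c_M\colon\Delta_A(D(M))_C\xrightarrow{\ \cong\ }\Delta_A(M)_C ,
\end{equation}
compatible with base change and with short exact sequences.

\begin{lemma}\label{lem:galois}
For $\sigma\in G_L$ we have $\sigma\circ c_M\circ\sigma^{-1}=\delta_M(\tau(\sigma))\,\mathrm{sgn}(\chi_{\cyc}(\sigma))^m\,c_M$.
\end{lemma}
\begin{proof}
We claim that $\delta_{D(M)}=\mathrm{sgn}^m\cdot\delta_M|_{\Qp^\times}$. The bundle $\det\Ind\cE(M)$ depends only on $m$ and on $\det\cE(M)$. So it suffices to treat the universal $L$-analytic character. Its base is reduced and the unitary characters are Zariski dense in it. For unitary characters the claim is the compatibility of class field theory with the transfer.

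Inside the fibres at $\infty_{\id}$, the element $\sigma$ acts on $\cL(M)$ by $\delta_M(\chi_{LT}(\sigma))$, on $\cL(D(M))$ by $\delta_{D(M)}(\chi_{\cyc}(\sigma))$, and trivially on $P(M)$. The lemma follows because \eqref{f:decomp} is equivariant.
\end{proof}

\subsection{The de Rham case}
Let $E\subset C$ be finite over $L$ and let $M$ be de Rham over $\cR_E$. In the de Rham context we extend scalars along $E\subset C$. Let $k_1,\dots,k_m$ be the Hodge-Tate weights of $M$, where $x$ has weight $1$, and put $h=\sum k_i$. Let $W=W(M)$ be the Weil representation underlying the Weil-Deligne representation of $M$. Then $\det W=\delta_Mx^{-h}$.

Let $\hat\cE$ be the completion of $\cE(M)$ at $\infty_{\id}$, so that $\bD_{\dR}(M)=\hat\cE[1/t_{LT}]^{G_L}$. The map $\exp$ is the connecting map of $M\to M[1/t_{LT}]$. The map $\exp^*$ sends a class to $v$ if its image in $H^1(G_L,\hat\cE)$ is $v\log\chi_{LT}$. We recall the explicit formulae \cite[Prop.~5.9, Def.~5.11]{MSVW}, in which $\iota_l$ is the expansion at $u_l$:
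\begin{itemize}
\item $\exp(v)=((\varphi-1)\tilde y,\fZ_n\tilde y)$, where $\tilde y\in M_C[1/t_{LT}]$ is such that $\iota_l(\tilde y)-v$ has no pole for all large $l$;
\item $\exp^*(y',y)$ is $\Omega/\pi^n$ times the $\Gamma_n$-invariant component of $\iota_l(y)$ for large $l$.
\end{itemize}

Call $M$, or $W$, \emph{regular} if neither $1$ nor $q^{-1}$ is an eigenvalue of the geometric Frobenius $\mathrm{Fr}$ on the inertia invariants $W^I$. This condition is stable under subquotients and extensions. It holds for $W$ if and only if it holds for $\Ind W$. For regular $W$ put
\[
\epsilon'(W,\psi)=\epsilon(W,\psi)\,\frac{\det(1-\mathrm{Fr}\mid W^I)}{\det(1-q^{-1}\mathrm{Fr}^{-1}\mid W^I)} .
\]
For regular $M$ the groups $H^0_{\an}(M)$ and $H^2_{\an}(M)$ vanish, and the sequence
\begin{equation}\label{f:BK}
0\to\bD_{\dR}(M)/\Fil^0\xrightarrow{\ \exp\ }H^1_{\an}(M)\xrightarrow{\ -\exp^*\ }\Fil^0\bD_{\dR}(M)\to0
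\end{equation}
is exact. For cyclotomic modules this is standard \cite[\S\S2--3]{Na1}. The general case is contained in the proof of Proposition \ref{prop:dRcomp}. We use \eqref{f:BK} to identify $\det H^1_{\an}(M)$ with $\det\bD_{\dR}(M)$.

Put $\Gamma^*(k)=(k-1)!$ for $k>0$ and $\Gamma^*(k)=(-1)^k/(-k)!$ for $k\le0$. For regular $M$, the de Rham $\epsilon$-isomorphism is the element of $\Delta_E(M)\otimes C=\Hom(\det H^1_{\an}(M),\cL(M))\otimes C$ given by
\begin{equation}\label{f:epsdR}
\eps^{\dR}(M)(v)=\frac{\epsilon'(W,\psi_u)}{\prod_i\Gamma^*(k_i)}\;\theta\bigl((\Omega t_{LT})^hv\bigr),\qquad v\in\det\bD_{\dR}(M).
\end{equation}
It is multiplicative in short exact sequences. For cyclotomic modules we always take $u=\zeta-1$ and $\Omega=1$.

\begin{remark}\label{rem:Omega}
\upshape
The definition in \cite[\S7.4.2]{MSVW} covers all de Rham modules. It uses \cite[Prop.~5.18]{MSVW}, whose proof needs a triangulation only for the Euler characteristic, now given by Corollary \ref{cor:rankone}. For regular $M$ it unwinds to \eqref{f:epsdR}. Indeed, the dual of the exponential map of the dual module is $-\exp^*$ by \cite[Prop.~5.16, Rem.~4.17]{MSVW}, and the terms $\bD_{\mathrm{cris}}$ together with the $\epsilon$-constant give $\epsilon'$.

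There is one exception. The $\Gamma$-factor is printed there as $\prod(\Omega^{k_i}\Gamma^*(k_i))^{-1}$, whereas we use $\prod(\Omega^{-k_i}\Gamma^*(k_i))^{-1}$ for all de Rham modules. Proposition \ref{prop:rankone} shows that our exponent is forced. For $L\ne\Qp$ we have $|\Omega|\ne1$, while an invertible function on an open disk has constant absolute value, so at most one of the two versions can be interpolated. The change affects neither multiplicativity nor modules of weight zero.
\end{remark}

\begin{proposition}\label{prop:dRcomp}
For regular $M$ we have $c_M(\eps^{\dR}(D(M)))=g_L^m\,\delta_M(a)\,\eps^{\dR}(M)$.
\end{proposition}
\begin{proof}
Put $D=D(M)$. Then $W(D)=\Ind W$ is regular. By Lemma \ref{lem:P} we have $\bD_{\dR}(D)=P(M)\oplus\bD_{\dR}(M)$, with $P(M)$ of weight zero.

The map $H^1_{\an}(M)\to H^1(D)$ commutes with $\exp$, by functoriality of connecting maps. It commutes with $\exp^*$, because $\log\chi_{\cyc}-\log\chi_{LT}$ is the coboundary of $\log(t/t_{LT})\in\mathbf B_{\dR}^+$. By \eqref{f:tate}, the map $H^1(D)\to P(M)$ is the first component of $-\exp^*$. So Theorem \ref{thm:triangle} and \eqref{f:BK} for $D$ imply the vanishing of $H^0_{\an}(M)$ and $H^2_{\an}(M)$, and \eqref{f:BK} for $M$. They also show that $\det H^1(D)=\det P(M)\otimes\det H^1_{\an}(M)$ matches the decomposition of $\bD_{\dR}(D)$. The latter is compatible with \eqref{f:decomp}.

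The ratio of $c_M(\eps^{\dR}(D))$ to $\eps^{\dR}(M)$ is therefore
\[
\frac{\epsilon'(\Ind W,\psi_\zeta)}{\epsilon'(W,\psi_u)}\cdot\theta\Bigl(\frac{t}{\Omega t_{LT}}\Bigr)^h .
\]
Local $L$-factors are inductive, and $\epsilon$-constants are inductive in degree zero. Apply this to $W-m\cdot\mathbf 1$, and use $\psi_\zeta\circ\Tr=\psi_u(a\,\cdot)$ and $\epsilon(\mathbf 1,\psi_u)=1$. The first factor is then $g_L^m\det W(a)$. The second is $a^h$ by Lemma \ref{lem:period}. Finally $\det W(a)\,a^h=\delta_M(a)$.
\end{proof}

\subsection{The explicit reciprocity formula in rank one}
Let $y\in M_C^{\Psi=1}$. As $\fZ_n$ is invertible on $M_C^{\Psi=0}$, the pair $(\fZ_n^{-1}(\varphi-1)y,\,y)$ is a cocycle. Put
\begin{equation}\label{f:sp}
\spe(y)=\frac{q-1}{q}\cdot\frac{\pi^n}{\Omega}\cdot\bigl(\Gamma_L\text{-invariant component of its class}\bigr)\in H^1_{\an}(M)_C .
\end{equation}
This is independent of $n\gg0$, since $\fZ_{n+1}/\fZ_n$ has augmentation $\pi$.

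Call $\lambda\in E^\times$ \emph{generic} if neither $\lambda$ nor $q\lambda$ lies in $\pi^{\ZZ}$. Then $1-\lambda\varphi$ is bijective on the ring $\cR_C^+$ of functions on the open disk. We put $f_\lambda=(1-\lambda\varphi)^{-1}\eta(-1,Z)$. For an $L$-analytic character $\delta$ with $\delta(\pi)=\lambda$ put $y_\delta=-f_\lambda\mathbf e_\delta$, so that $(\varphi-1)y_\delta=\eta(-1,Z)\mathbf e_\delta$.

By \cite[\S4.4, Lemmas 8.3, 8.10]{MSVW}, the map $\Psi-1$ is surjective on $\cR_C(\delta)$, and its kernel is free over $D(\Gamma_L,C)$ on $y_\delta$. Hence $\spe(y_\delta)$ is a basis of $H^1_{\an}$. By its definition it depends analytically on $\delta|_{\Gamma_L}$. The next result is the computation of \cite[Props.~8.11, 8.14]{MSVW}, which follows \cite{Na1}. We repeat it in order to fix the constants.

\begin{proposition}\label{prop:rankone}
Let $\delta=\delta_0x^k$ with $\delta_0$ locally constant and $\delta(\pi)$ generic. Then $\cR_E(\delta)$ is regular and $\eps^{\dR}(\cR_E(\delta))$ sends $\spe(y_\delta)$ to $\mathbf e_\delta$.
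\end{proposition}
\begin{proof}
Put $\lambda=\delta(\pi)$ and $\mu=\delta_0(\pi)=\lambda\pi^{-k}$. As $\mu$ is generic, the module is regular. Put $\mathbf e_0=t_{LT}^{-k}\mathbf e_\delta$ and $y_0=f_\mu\mathbf e_0$, so that $\Psi y_0=y_0$. Let $v_n$ be the constant term of $\iota_n(y_0)$ with respect to $\mathbf e_0$. The equation defining $f_\mu$ gives
\[
v_n=\mu^{-n}f_\mu(u_n)\,\mathbf e_0=\Bigl(\frac1{1-\mu}+\sum_{l=1}^n\mu^{-l}\eta(-1,u_l)\Bigr)\mathbf e_0\in(L_n\otimes_LC)\,\mathbf e_0 .
\]
For large $n$ let $v$ be $\frac{q-1}{q}$ times the average of $v_n$ over $\Gamma_L$.

Consider the average of $\delta_0(b)\psi_u(-b/\pi^l)$ over $b\in o_L^\times$. If $\delta_0$ has conductor $c\geq1$, it vanishes unless $l=c$. For $l=c$ it equals $\frac q{q-1}\mu^c\epsilon(\delta_0,\psi_u)^{-1}$. If $\delta_0$ is unramified, it equals $-1/(q-1)$ for $l=1$ and vanishes for $l>1$. In both cases we obtain
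\[
\theta(t_{LT}^kv)=\epsilon'(\delta_0,\psi_u)^{-1}\mathbf e_\delta .
\]
It remains to show that $\spe(y_\delta)$ corresponds to $\Gamma^*(k)\Omega^{-k}v$ under \eqref{f:BK}. We use $\partial f_\nu=-\Omega f_{\pi\nu}$, which follows from $\partial\varphi=\pi\varphi\partial$.

Let $k\le0$. By Taylor's formula, the term of degree $-k$ in $\iota_n(f_\lambda\mathbf e_\delta)$ is $\frac{(-\Omega)^{-k}}{(-k)!}v_n$. Hence $-\exp^*(\spe(y_\delta))=\Gamma^*(k)\Omega^{-k}v$.

Let $k\ge1$. Then
\[
y_\delta=-(-\Omega)^{-k}t_{LT}^k\partial^k(f_\mu)\,\mathbf e_0=\fZ_n\tilde y,\qquad
\tilde y=-(-\Omega)^{-k}\frac{\nabla}{\fZ_n}(\nabla-1)\cdots(\nabla-k+1)\,y_0 .
\]
The factor $\nabla-j$ kills the term of degree $j$ in $\iota_l(y_0)$. On the constant term $v_l$, the operator $\nabla/\fZ_n$ acts as $\Omega/\pi^n$ times the average over $\Gamma_n$. For $l\ge n$ this average is $v_n$, because $\Psi y_0=y_0$. Hence $\iota_l(\tilde y)\equiv(k-1)!\,\Omega^{-k}\frac{\Omega}{\pi^n}v_n$ modulo $t_{LT}^k\mathbf e_0=\mathbf e_\delta$. This gives $\spe(y_\delta)=\exp(\Gamma^*(k)\Omega^{-k}v)$.
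\end{proof}

\section{\texorpdfstring{$\epsilon$}{Epsilon}-isomorphisms for cyclotomic modules}\label{sec:cyc}

In this section $L=\Qp$, $LT=\hat{\mathbb G}_m$ and $\Gamma=\Zp^\times$. Let $D$ be a module of rank $m$ over $\cR_A$ with model $D^r$, where $r\le1/p$. For $n\ge2$ put $\gamma_n=\exp(p^n)$, so that $\fZ_n=\gamma_n-1$.

We use the following facts from \cite[Prop.~3.3.2, Thms.~4.4.6, 4.4.8]{KPX}. The cohomology of $\Dfm(D)$ is a perfect complex $\RG_{\Iw}(D)$ on $\cW=\fX_\Gamma\times\Sp A$, with fibre $\RG(D)$ at the trivial character. Its first cohomology is $H^1_{\Iw}(D)=D^{\Psi=1}$. Its second cohomology is $D/(\Psi-1)$, which is finite over $A$. We normalise these identifications so that specialisation to $H^1(D)$ is the map \eqref{f:sp}. This is the normalisation of Fontaine's isomorphism $H^1_{\Iw}(T)\cong\bD(T)^{\Psi=1}$ for Galois lattices \cite[\S II.1]{CC99}.

\subsection{Iwasawa cohomology near the boundary}
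For compact $I\subset(0,r]$ we have
\begin{equation}\label{f:psi0}
(D^{I/p^n})^{\Psi=0}=\ZZ[\Gamma]\otimes_{\ZZ[\Gamma_n]}(1+Z)\varphi^n(D^I).
\end{equation}
The element $\gamma_n-1$ sends $(1+Z)\varphi^n(y)$ to $(1+Z)\varphi^n(Y_ny)$, where
\[
Y_n=(1+Z)^{a_n}\gamma_n-1,\qquad a_n=p^{-n}(\exp(p^n)-1).
\]

\begin{lemma}\label{lem:perturb}
For large $n$ the rule $f\cdot y=f(Y_n)y$ defines a second $\cR_A^I$-module structure $D_n^I$ on $D^I$. There are $\cR_A^I$-linear isomorphisms $U_n\colon D^I\to D_n^I$ which tend to the identity in operator norm.
\end{lemma}
\begin{proof}
We have $a_n\to1$, and $\gamma_n\to1$ in operator norm on $D^I$ \cite[Lem.~2.2.14]{KPX}. So $\|Y_n^{\pm1}-Z^{\pm1}\|\le\kappa_n|Z^{\pm1}|_I$ with $\kappa_n\to0$. If $\kappa_n<1$, telescoping gives $\|Y_n^k-Z^k\|\le\kappa_n|Z^k|_I$ for all $k\in\ZZ$. Hence $f(Y_n)$ converges and $\|f(Y_n)-f(Z)\|\le\kappa_n|f|_I$.

Choose $e_i\in D^I$ and linear forms $\lambda_i$ with $y=\sum\lambda_i(y)e_i$ for all $y$. Put $U_n(y)=\sum\lambda_i(y)(Y_n)\,e_i$. This map is linear from $D^I$ to $D^I_n$ and tends to the identity, so it is bijective for large $n$.
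\end{proof}

Let $\cW_n^I\subset\cW$ be the locus $v_p(\gamma_n-1)\in I$. Its ring of functions is $\ZZ[\Gamma]\otimes_{\ZZ[\Gamma_n]}\cR_A^I$, where $Z=\gamma_n-1$. It acts on \eqref{f:psi0} whenever $D_n^I$ is defined.

\begin{proposition}\label{prop:boundary}
There is an integer $n_0$, independent of $I$, with the following property. Let $n\ge n_0$, and suppose that $D_n^I$ is defined and projective of rank $m$. Then $\RG_{\Iw}(D)|_{\cW_n^I}$ is a vector bundle in degree one, and $\varphi-1$ maps it isomorphically onto \eqref{f:psi0}.
\end{proposition}
\begin{proof}
Put $I_k=[r/p^{k+1},r/p^k]$ and $J_k=\{r/p^k\}$. The \v{C}ech complex $[\prod_{k\ge0}D^{I_k}\to\prod_{k\ge1}D^{J_k}]$ resolves $D^r$. Omitting the first factor of each product gives a resolution of $D^{r/p}$. Between these two complexes $\varphi-1$ is termwise surjective, with kernel $[D^{I_0}\to D^{J_1}]$. So this kernel is $\Gamma$-equivariantly quasi-isomorphic to $[D^r\xrightarrow{\varphi-1}D^{r/p}]$.

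Choose $n_0$ such that $\|\gamma_n-1\|<p^{-r}$ on $D^{I_0}$ and $D^{J_1}$ for all $n\geq n_0$. Let $(\mathfrak p,\vartheta)$ be a closed point of $\cW_n^I$, and extend scalars so that it is rational. Then $N=\gamma_n-\vartheta(\gamma_n)$ is invertible on $D^{I_0}$ and $D^{J_1}$, because $|\vartheta(\gamma_n)-1|\ge p^{-r}$. Hence $N$ is bijective on $(D/\mathfrak p)^{\varphi=1}$, so $H^0$ of the fibre at our point vanishes. It is also bijective on $Q=D^{r/p}/(\varphi-1)D^r$.

The operator $\Psi$ is locally nilpotent on $D/D^r$. The identity $\Psi(\varphi-1)=1-\Psi$ therefore gives an exact sequence
\[
D^{\Psi=1}\xrightarrow{\varphi-1}(D^{r/p})^{\Psi=0}\to Q\to D/(\Psi-1)\to0 .
\]
On the finite $A$-module $D/(\Psi-1)$ the map $N$ is surjective, hence bijective. So $H^2$ of the fibre vanishes too, and $\RG_{\Iw}(D)|_{\cW_n^I}$ is a vector bundle of rank $m$ in degree one.

It also follows that $N$ is bijective on the cokernel of the first arrow. Thus $D^{\Psi=1}$ surjects onto $(D^{r/p})^{\Psi=0}/N$. As $(D^{r/p})^{\Psi=0}$ is dense in \eqref{f:psi0}, the module $D^{\Psi=1}$ surjects onto the fibre of \eqref{f:psi0} at our point. A surjection between vector bundles of equal rank is an isomorphism.
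\end{proof}

\subsection{Construction}
Take $I=[r/p,r]$. For large $n$, Proposition \ref{prop:boundary} gives an isomorphism
\[
\alpha_n\colon\cO(\cW_n^I)\otimes_{\cR_A^I}D^I\to H^1_{\Iw}(D)|_{\cW_n^I},\qquad y\mapsto(\varphi-1)^{-1}\bigl((1+Z)\varphi^n(U_ny)\bigr).
\]
Define a trivialisation $\beta_n$ of $\det\RG_{\Iw}(D)\otimes\cL(D)$ over $\cW_n^I$ by
\begin{equation}\label{f:beta}
\beta_n\bigl((\det\alpha_n)(e)\bigr)=\delta_D(-1)\,\delta_D(p)^n\,e\qquad(e\in\cL(D)).
\end{equation}
Two choices of the sequence $(U_n)$ differ by linear automorphisms of $D^I$ which tend to the identity. So the ratio of the resulting trivialisations tends to $1$.

\begin{lemma}\label{lem:cauchy}
Let $J=\{r/p\}$, so that $\cW_n^J=\cW_{n+1}^{\{r\}}$. The norm of $\beta_{n+1}/\beta_n-1$ on this space tends to $0$.
\end{lemma}
\begin{proof}
We have $D^J=\bigoplus_{j=0}^{p-1}(1+Z)^j\varphi(D^{\{r\}})$. Since $\gamma_n^p=\gamma_{n+1}$, we have $(1+Y_n)^p\varphi=\varphi\circ(1+Y_{n+1})$. Hence
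\[
U_n'\Bigl(\sum_j(1+Z)^j\varphi(y_j)\Bigr)=\sum_j(1+Y_n)^j\varphi(U_{n+1}y_j)
\]
defines linear maps $U'_n\colon D^J\to D_n^J$, and they tend to the identity. Let $\alpha_n'$ and $\beta_n'$ be defined using $U_n'$. Then $\alpha_{n+1}(y)=\alpha_n'(\varphi y)$. As $\varphi e=\delta_D(p)e$ for $e\in\cL(D)$, we get $\beta_{n+1}=\beta_n'$. Finally $\beta_n'/\beta_n\to1$.
\end{proof}

The constant term in the next lemma is, up to normalisation, a Contou-Carr\`ere symbol with $z$.

\begin{lemma}[Birkhoff factorisation]\label{lem:birkhoff}
Let $\mathcal N$ be a line bundle on the disk $\{v_p(z)\ge s\}\times\Sp A$, and let $\beta$ be a trivialisation on the circle $v_p(z)=s$. There is a unique trivialisation $b$ of $\mathcal N$ on the disk with $\beta/b=z^kf$, where $k$ is a locally constant integer and $f$ is a unit on $\{v_p(z)\le s\}\subset\mathbb P^1_A$ with $f(\infty)=1$.

The element $\langle\beta\rangle=b(0)$ is compatible with tensor products and with base change. It does not change if the circle moves within an annulus on which $\beta$ is a trivialisation. For a function $f$ on the circle with $|f-1|<1$ we have $|\langle f\rangle-1|\le|f-1|$.
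\end{lemma}
\begin{proof}
Use $\beta$ to glue $\mathcal N$ to the trivial bundle on the outer disk. By GAGA the result is $\cO(k)$ tensored with a line bundle from $A$. The latter is trivialised by the fibre at $\infty$. This gives existence. Uniqueness holds because $\cO(k)$ is nontrivial for $k\neq0$ and $\cO(\mathbb P^1_A)=A$. The compatibilities follow from uniqueness. If $|f-1|<1$, successive approximation writes $f$ as a product of a series in $z$ and a series in $z^{-1}$ with constant term $1$, both within $|f-1|$ of $1$.
\end{proof}

The identity component of $\cW$ is an open disk over $A$. We use the coordinate $z=\gamma-1$, where $\gamma=\exp(p)$ for odd $p$ and $\gamma=\exp(4)$ for $p=2$. This component meets $\cW_n^I$ in an annulus. So $\langle\beta_n\rangle$ is a basis of $\Delta_A(D)$. By Lemmas \ref{lem:cauchy} and \ref{lem:birkhoff}, these bases converge to a basis.

\begin{definition}
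We put $\eps^{\cyc}(D)=\lim_n\langle\beta_n\rangle$.
\end{definition}

\begin{proposition}\label{prop:cyc}
The basis $\eps^{\cyc}(D)$ is independent of $r$ and of the $U_n$. It is compatible with base change and multiplicative in short exact sequences. For a de Rham character $\delta$ with $\delta(p)$ generic, we have $\eps^{\cyc}(\cR_E(\delta))=\eps^{\dR}(\cR_E(\delta))$.
\end{proposition}
\begin{proof}
Independence of the $U_n$ follows from the remark after \eqref{f:beta}. To compare $r$ with $r'<r$, define $\beta_n$ on the larger interval $[r'/p,r]$. The explicit $U_n$ of Lemma \ref{lem:perturb} commute with base change. For a short exact sequence, choose the $e_i$ and $\lambda_i$ adapted to an $\cR_A^I$-linear splitting. Then $U_n$ respects the sequence, so $\beta_n$ is multiplicative.

For $\cR_E(\delta)$ take $U_n(\mathbf e_\delta)=\mathbf e_\delta$. Let $\sigma_{-1}\in\Gamma$ be the element $-1$. Then $\alpha_n(\mathbf e_\delta)=\delta(-1)\delta(p)^n\sigma_{-1}y_\delta$. On the identity component $\sigma_{-1}=1$, so $\beta_n$ is the restriction of the global trivialisation $y_\delta\mapsto\mathbf e_\delta$. Hence $\eps^{\cyc}$ sends $\spe(y_\delta)$ to $\mathbf e_\delta$. Now apply Proposition \ref{prop:rankone}.
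\end{proof}

\subsection{Integrality}
Let $R$ be a complete noetherian local flat $\Zp$-algebra with finite residue field. Let $T$ be a free $R$-module of rank $m$ with a continuous action of $G_{\Qp}$, and let $\bD(T)$ be its \'etale $(\varphi,\Gamma)$-module. Let $\cL(T)\subset\det\bD(T)$ be the free $R$-module of rank one on which $\varphi$ and $\Gamma$ act through $\det T$. Kato's fundamental line, in the form used in \cite{Na2}, is
\[
\Delta_R(T)={\det}_R\RG(G_{\Qp},T)\otimes(\cL(T),m).
\]
For a continuous map $R\to A$ and $D=\bD_{\mathrm{rig}}^\dagger(T\otimes A)$, the complexes $\RG(D)$ and $\RG_{\Iw}(D)$ are base changes of the corresponding complexes for $T$ \cite{Po}, \cite[Cor.~4.4.11]{KPX}. In particular $\Delta_R(T)\otimes A=\Delta_A(D)$.

\begin{proposition}\label{prop:integral}
There is a basis of $\Delta_R(T)$ whose image under every continuous map $R\to A$ is $\eps^{\cyc}(\bD^\dagger_{\mathrm{rig}}(T\otimes A))$.
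\end{proposition}
\begin{proof}
Suppose first that $R$ is finite over $\Zp$, with maximal ideal $\fm$ and residue field $k$. Put $A=R[1/p]$, with the gauge norm of $R$. It suffices to show that $\langle\beta_n\rangle$ is a basis of $\Delta_R(T)$ for all large $n$.

\emph{Step 1. Integral Iwasawa classes.} Put $\Lambda=R[[\Gamma]]$, and let $\bar\Lambda$ be the artinian ring $k[[\Gamma]][(\gamma_2-1)^{-1}]$. Let $\Lambda'$ be the semilocal ring obtained from $\Lambda$ by inverting all elements which become units in $\bar\Lambda$. As $H^2_{\Iw}(T/\fm)$ is finite, the perfect complex $\RG_{\Iw}(T)\otimes^{\mathbb L}\bar\Lambda$ has cohomology only in degree one. This cohomology has finite projective dimension over an artinian ring, so it is projective. By Nakayama's lemma $\RG_{\Iw}(T)\otimes\Lambda'$ is a free module of rank $m$ in degree one.

Choose a basis $y_1,\dots,y_m\in\bD(T)^{\Psi=1}$ of this module, and a $\Lambda$-basis $b$ of $\det\RG_{\Iw}(T)^{-1}$. Then
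\[
f_1\cdot y_1\wedge\dots\wedge y_m=f_2\cdot b
\]
for some $f_1,f_2\in\Lambda$ which are units in $\bar\Lambda$.

\emph{Step 2. An integral model.} Let $\cO^r\subset\cR_A^{\{r\}}$ be the closed subring of series with coefficients in $R$. Its elements satisfy
\begin{equation}\label{f:hadamard}
|f|_s\le|f|_r^{s/r}\qquad(0<s\le r).
\end{equation}
By \cite{CC98}, for small $r$ the module $\bD(T)$ has a model $\bD^r$ over $\cO^r$ with a basis $e_1,\dots,e_m$. We may assume that $e=e_1\wedge\dots\wedge e_m$ generates $\cL(T)$. We may also assume $y_j\in\bD^r$, since $\bD(T)^{\Psi=1}$ is overconvergent \cite[Prop.~III.3.2]{CC99}.

Give $D^{\{s\}}$ the norm for which the $e_i$ are orthonormal. We claim that, for large $n$,
\[
\|Y_n-Z\|_s<|Z|_s\qquad\text{for all }s\le r.
\]
Indeed $(1+Z)^{a_n-1}-1$ and $\gamma_n(Z)/Z-1$ lie in the ideal $(p,Z)^2$ of $\Zp[[Z]]$, so they have norm less than $|Z|_s$. The matrix $G_n$ of $\gamma_n$ satisfies $|G_n-1|_r<|Z|_r$ for large $n$. By \eqref{f:hadamard} the same inequality then holds for all $s\le r$. This proves the claim.

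Define $U_n$ using the basis $e_i$. The proof of Lemma \ref{lem:perturb} gives $\|U_n-1\|_s<1$ for all $s\le r$. By Proposition \ref{prop:boundary}, formula \eqref{f:beta} then defines a trivialisation $\beta_n$ on every circle $v_p(\gamma_n-1)=s$ with $s\le r$. Moreover $Y_n^{\pm1}$ and $U_n^{\pm1}$ preserve the closed subgroup $\bD^r$ of $D^{\{r\}}$, the inverses being given by geometric series. So the integral version of \eqref{f:psi0} gives
\[
(\varphi-1)y_j=\sum_iB_{ij}\cdot(1+Z)\varphi^n(e_i),\qquad B_{ij}\in\ZZ[\Gamma]\otimes_{\ZZ[\Gamma_n]}\cO^r .
\]

The group $\bD(T/\fm)^{\varphi=1}$ is finite. Hence the reductions of the $(\varphi-1)y_j$ are linearly independent over $\bar\Lambda$. So the matrix $B$ is injective on $\bar\Lambda^m$, hence invertible over $\bar\Lambda$.

Put $f_0=\det B$ and pass to the identity component. There $f_0,f_1,f_2$ are Laurent series in $z$ with coefficients in $R$. They converge near the boundary and are nonzero modulo $\fm$. We have
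\[
\beta_n(b)=\delta_D(-1)\delta_D(p)^n\,\frac{f_0f_1}{f_2}\,e .
\]
Here $\delta_D(-1)\delta_D(p)^n\in R^\times$. For large $n$ the function $f_0f_1/f_2$ is analytic and invertible on the whole annulus $0<v_p(\gamma_n-1)\le r$. So $\langle\beta_n\rangle$ may be computed on a circle arbitrarily close to the boundary.

\emph{Step 3. On such a circle $\langle f\rangle\in R^\times$ for $f=f_0,f_1,f_2$.} Apply Weierstrass preparation over the artinian ring $R/p$ and lift the result. This gives $f\equiv z^j(1+w)f'$ modulo $p$, with $j\in\ZZ$, $w\in z^{-1}\fm[z^{-1}]$ and $f'\in R[[z]]^\times$. A power of $w$ is divisible by $p$. So $1+w$ is a unit on the outer disk of any circle close to the boundary, and its inverse has coefficients in $R$. Hence $f=z^j(1+w)f'(1+pf'')$, where $f''$ has coefficients in $R$ and converges near the boundary. By \eqref{f:hadamard} we have $|pf''|<1$ close to the boundary. Thus $\langle f\rangle\in f'(0)(1+pR)$. This settles the case where $R$ is finite over $\Zp$.

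\emph{Step 4. The general case.} Consider the ideals $\mathfrak a\subset R$ for which $R/\mathfrak a$ is finite and flat over $\Zp$. They are closed under finite intersections. Their intersection is zero, by Krull's theorem for $R[1/p]$. As $R$ is compact, $R=\varprojlim R/\mathfrak a$. The bases constructed over the rings $R/\mathfrak a$ are compatible, so they define a basis of $\Delta_R(T)$. The required equality over $A$ can be checked in the finite-dimensional quotients of $A$. In each of these the image of $R$ is some $R/\mathfrak a$.
\end{proof}

\section{\texorpdfstring{$\epsilon$}{Epsilon}-isomorphisms for analytic modules}\label{sec:main}

We return to an arbitrary field $L$.

\begin{definition}\label{def:eps}
For an $L$-analytic module $M$ of rank $m$ over $\cR_A$ we put
\[
\eps(M)=g_L^{-m}\,\delta_M(a)^{-1}\,c_M\bigl(\eps^{\cyc}(D(M))\bigr).
\]
\end{definition}

\subsection{Properties (i), (iii) and (iv)}
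The assertion of Theorem A about $\det M$ is Corollary \ref{cor:rankone}. Base change and multiplicativity follow from Proposition \ref{prop:cyc}. As in \cite{MSVW}, when changing $u$ we regard the Robba ring as a fixed subring of the perfect Robba ring. Then $c_M$ does not depend on $u$. Replacing $u$ by $bu$ replaces $a$ by $a/b$. This proves (i).

The element $\eps^{\cyc}(D(M))$ is defined over $A$. So (iii) follows from Lemma \ref{lem:galois} and \eqref{f:gauss}.

For (iv) we may assume that $R$ is local. Kato's fundamental line of a representation $T$ of $G_L$ is
\[
\Delta_R(T)=\Delta_R(\Ind T)={\det}_R\RG(G_L,T)\otimes(\cL(\Ind T),dm).
\]
Let $\eps_R(T)$ be the basis given by Proposition \ref{prop:integral} for $\Ind T$, divided by the unit $\det T(a)\in R^\times$. If $M$ is attached to $T\otimes A$, then $D(M)=\bD^\dagger_{\mathrm{rig}}(\Ind T\otimes A)$ and $\delta_M=\det T$. This proves (iv).

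\subsection{D\'evissage}
We use the $p$-adic monodromy theorem in the following form \cite[\S2.3]{Be08}: de Rham equivariant bundles are equivalent to filtered $(\varphi,N,G_L)$-modules. Changing the filtration modifies the bundle at $\infty$. By Theorem \ref{thm:equiv}(ii), the $L$-analytic modules are those whose filtration is trivial at $\infty'$. In particular, after enlarging $E$, every Weil representation $W$ comes from a de Rham module $M_W$ with $N=0$ and all weights zero.

\begin{lemma}\label{lem:devissage}
Let $\rho$ be a $C^\times$-valued function on de Rham $L$-analytic modules, or only on the regular ones. Suppose that $\rho$ is invariant under enlarging $E$, multiplicative in short exact sequences, and equal to $1$ on $\cR_E(\delta)$ whenever $\delta(\pi)$ is generic. Then $\rho(M)=\prod_i\rho(M_{W_i})$, where the $W_i$ are the irreducible constituents of $W(M)$.
\end{lemma}
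\begin{proof}
Let $M'\subset M$ arise from lowering one jump of the filtration on $\bD_{\dR}(M)$ by one. The quotient $Q=\cE(M)/\cE(M')$ is the skyscraper sheaf $E\otimes_LC(k)$ at $\infty_{\id}$, for some $k\in\ZZ$. Put $M_1=\cR_E(\delta^{\un}_\lambda x^k)$ with $\lambda$ generic. Then also $Q\cong\cE(M_1)/\cE(t_{LT}M_1)$.

The fibre product $\cE(M)\times_Q\cE(M_1)$ is a modification of $\cE(M\oplus M_1)$ at $\infty_{\id}$. So it comes from a de Rham $L$-analytic module $M_2$, which is regular if $M$ is. There are exact sequences
\[
0\to M'\to M_2\to M_1\to0,\qquad0\to t_{LT}M_1\to M_2\to M\to0 .
\]
Hence $\rho(M')=\rho(M_2)=\rho(M)$.

Finitely many such steps, in both directions, lead to the trivial filtration. A module with trivial filtration is a successive extension of the $M_{W_i}$.
\end{proof}

\subsection{Property (ii): regular case}
For a regular cyclotomic de Rham module $D$ put $\rho(D)=\eps^{\cyc}(D)/\eps^{\dR}(D)\in C^\times$. By Proposition \ref{prop:dRcomp},
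\begin{equation}\label{f:ratio}
\eps(M)/\eps^{\dR}(M)=\rho(D(M))
\end{equation}
for every $L$ and every regular $L$-analytic $M$. So the regular case of (ii) follows from the next proposition.

\begin{proposition}
We have $\rho=1$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:cyc} and Lemma \ref{lem:devissage} for $\Qp$, the number $\rho(D)$ depends only on the class of $W(D)$ in the Grothendieck group of regular Weil representations. We write it as $\rho(W)$.

\emph{Step 1. The function $\lambda\mapsto\rho(W\otimes\delta_\lambda^{\un})$ is analytic and invertible on the regular locus.} This locus is the complement of a finite set in $\mathbb G_m$. On it, the cohomology of the family $M_W(\delta_\lambda^{\un})$ is a vector bundle in degree one. The twist does not change the completion at $\infty$. So $\bD_{\dR}$ is constant, and $\exp$ and $\exp^*$ are maps of vector bundles. The factor $\epsilon'$ is rational in $\lambda$. Thus $\eps^{\dR}$ is an analytic trivialisation, and so is $\eps^{\cyc}$.

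\emph{Step 2. For each finite extension $F/\Qp$ there is a constant $\rho_F$ such that $\rho(\Ind_F^{\Qp}\delta_0)=\rho_F$ for all regular locally constant characters $\delta_0$ of $F^\times$.} We apply the preceding constructions with $L=F$. Put $\rho_F(\mu)=\rho(\Ind\delta^{\un}_\mu)$. Let $f$ be the residue degree of $F$. By Step 1, the function $\rho_F(\nu^f)=\rho(\Ind\mathbf 1\otimes\delta_\nu^{\un})$ is analytic and invertible for large $|\nu|$. Such a function is meromorphic at infinity, since one term of its Laurent series dominates. So $\rho_F(\mu)$ has a limit $\rho_F\in C\cup\{\infty\}$ as $|\mu|\to\infty$.

Fix a generic $\lambda$. For $\vartheta\in\fX_{\Gamma_F}$ let $\delta$ be the character with $\delta(\pi)=\lambda$ and $\delta|_{\Gamma_F}=\vartheta$. Define $G(\vartheta)$ by
\[
\eps(\cR(\delta))(\spe(y_\delta))=G(\vartheta)\,\mathbf e_\delta .
\]
Definition \ref{def:eps} applies to families, so $G$ is an invertible analytic function on $\fX_{\Gamma_F}$ over $C$. If $\delta=\delta_0x^k$ is de Rham, then $G(\vartheta)=\rho(\Ind\delta_0)$ by \eqref{f:ratio} and Proposition \ref{prop:rankone}. In particular
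\[
G(x^k)=\rho_F(\lambda\pi^{-k})\qquad(k\in\ZZ).
\]
The characters $x^{j!}$ of $\Gamma_F$ tend to the trivial character. Hence $\rho_F(\lambda)=\lim_j\rho_F(\lambda\pi^{-j!})=\rho_F$. This holds for every generic $\lambda$, so $G(x^k)=\rho_F$ for all $k$. By Lemma \ref{lem:density}(i) the function $G$ is constant. Evaluating it at characters of finite order proves the claim when $\delta_0(\pi)$ is generic. By Step 1 it follows in general.

\emph{Step 3.} Every irreducible Weil representation is an unramified twist of a representation $W$ with finite image. By Brauer induction in degree zero \cite[Prop.~1.5]{De}, we can write
\[
W-\dim W\cdot\mathbf 1=\sum_in_i\Ind_{F_i}^{\Qp}(\delta_i-\mathbf 1)
\]
with characters $\delta_i$ of finite order. Twist by $\delta_\lambda^{\un}$, where $\lambda$ is generic and makes all terms regular. Step 2 and Proposition \ref{prop:cyc} give $\rho(W\otimes\delta^{\un}_\lambda)=\rho(\delta_\lambda^{\un})^{\dim W}=1$. By Step 1 this holds on the whole regular locus.
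\end{proof}

\subsection{Property (ii): exceptional case}
For an arbitrary de Rham $L$-analytic module $M$ put $\rho(M)=\eps(M)/\eps^{\dR}(M)$. This is multiplicative by \cite[Prop.~7.14(i)]{MSVW}, and it equals $1$ on regular modules. An irreducible Weil representation which is not regular is the character $\delta^{\un}_1$ or $\delta^{\un}_{1/q}$. By Lemma \ref{lem:devissage} it remains to treat $\cR_E(\delta)$ for these two characters.

Here we use \cite[Thm.~8.6]{MSVW}, in weight zero only. It gives a trivialisation of $\Delta(\Dfm(\cR_E(\delta)))$ over $C$ which specialises to $\eps^{\dR}(\cR(\delta\vartheta))$ for every $\vartheta$ of finite order. For $\vartheta\ne1$ the module $\cR(\delta\vartheta)$ is regular, so there this trivialisation agrees with ours. By Lemma \ref{lem:density}(ii) the two agree everywhere, in particular at $\vartheta=1$. This completes the proof of Theorem A.

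\subsection{Descent to the character variety}
Over $C$, the variety $\fX$ is identified with the open unit disk, and the Dirac distribution of $b\in o_L$ becomes $\eta(b,Z)$ \cite{ST}. Applying $\sigma\in G_L$ to the coefficients of $\eta(b,Z)$ gives $\eta(b,[\tau(\sigma)](Z))$. So the Galois action defining $\fX$ corresponds to the twisted action
\[
\sigma^*=\tau(\sigma)^{-1}\circ\sigma,
\]
where $\sigma$ acts on coefficients and $\tau(\sigma)$ acts as an element of $\Gamma_L$.

The annuli $v_p(Z)\in I$ are stable under this action, so they descend to affinoid subdomains $\fX^I$ of $\fX$. An $L$-analytic module $N$ over $\cR_A(\fX)$ is a compatible system of vector bundles $N^I$ on the spaces $\fX^I\times\Sp A$, for $I\subset(0,r]$. It carries a Frobenius structure and an $L$-analytic action of $\Gamma_L$. For $A=L$ the equivalence in Theorem B is due to Berger, Schneider and Xie \cite{BSX}.

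\begin{proof}[Proof of Theorem B]
Choose $\Omega_0\in\bar L$ close to $\Omega$ and put $\xi=\log(\Omega/\Omega_0)$. Then $\xi$ is small, and $\sigma(\xi)=\xi+\log\tau(\sigma)$ on an open subgroup. For $y\in M^I$ the vector $\exp(\xi\nabla)y\in M_C^I$ is close to $y$ and has open stabiliser for the twisted action. The same holds for the dual of $M$. By Lemma \ref{lem:descent}, the twisted invariants $M^{\fX}$ form an $L$-analytic module over $\cR_A(\fX)$ with $(M^{\fX})_C=M_C$.

Conversely, given $N$, let $\sigma$ act on $N_C$ by the composite of $\tau(\sigma)$ with the action on coefficients. The vectors $\exp(-\xi\nabla)y$ for $y\in N^I$ have open stabiliser. So the invariants form an $L$-analytic module over $\cR_A$ with base change $N_C$. The two constructions are inverse to each other.

Put $N=M^{\fX}$. The complex $\RG_{\an}(N)$, the eigenspace $\cL(N)\subset\det N$ and the line $\Delta_A(N)$ are defined by the same formulae as for $M$. As $N_C=M_C$, the proof of Lemma \ref{lem:perfect} shows that $\RG_{\an}(N)$ is perfect, that $\cL(N)$ is invertible, and that $\Delta_A(N)_C=\Delta_A(M)_C$. Under this identification $\Delta_A(N)$ is the module of invariants of the twisted action.

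The commutative algebra $D(\Gamma_L,L)$ acts on $\RG_{\an}(M)$, in the derived category, through its augmentation. So $\Gamma_L$ acts trivially on $\det\RG_{\an}(M)$. It acts on $\cL(M)$ by $\delta_M$. Hence $\sigma^*=\delta_M(\tau(\sigma))^{-1}\sigma$ on $\Delta_A(M)_C$. By Theorem A(iii), the element $\eps(M)$ is fixed by every $\sigma^*$. It therefore lies in $\Delta_A(N)$, and it is a basis by faithful flatness.
\end{proof}

\begin{proof}[Proof of Corollary C]
By base change, the $\epsilon$-isomorphisms over the affinoid subdomains of $\fX_{\Gamma_L}$ glue. Part (i) follows from Theorem A(ii) and Lemma \ref{lem:density}(ii). Part (ii) is Theorem B for the family $\Dfm(M^{\fX})$. Part (iii) is Theorem A(iv) for $R=o_E[[\Gamma_L]]$, since $\Dfm(M)$ is attached to $T\otimes o_E[[\Gamma_L]]^\iota$.
\end{proof}

\begin{remark}\label{rem:sharp}
\upshape
\begin{enumerate}[(i)]
\item Let $L\ne\Qp$ and $m\geq1$. On the disk, $\eps(\Dfm(M))$ is not defined over any finite extension of $L$. Indeed $\delta_{\Dfm(M)}(b)=\delta_M(b)[b]^{-m}$ differs from $1$ unless $b^m=1$. The character $\tau$ has infinite image on every open subgroup of $G_L$, so the claim follows from Theorem A(iii).
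\item The period $\Omega$ enters \eqref{f:epsdR} only through $\Omega t_{LT}$. This is a function on $\fX$ defined over $L$, namely the derivative of a character at $0$. This explains the disappearance of $\Omega$ expected in \cite[Rem.~7.7(ii)]{MSVW}.
\item If $L/\Qp$ is unramified, then $g_L=1$ and $\eps(M)$ itself is an integral basis. If $L/\Qp$ is ramified, then $g_L$ is not a unit, and Theorem A(iv) shows that $g_L^m$ is the exact denominator.
\end{enumerate}
\end{remark}

\appendix
\section{Density argument}

\begin{lemma}\label{lem:density}
An invertible analytic function on $\fX_{\Gamma_L}$ over $C$ is determined by its values on either of the following sets:
\begin{enumerate}[(i)]
\item the characters $x^k$ with $k\in\ZZ$;
\item all but finitely many of the characters of finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Gamma_L=\mu\times U$ with $\mu$ finite cyclic and $U$ torsion free. The logarithm embeds $U$ with finite index in some $\pi^{-j}o_L$. So over $C$ there is a finite surjective homomorphism from the open unit disk, with the group law $LT$, onto $\fX_U$. In particular the smooth curve $\fX_U$ is connected. The components of $\fX_{\Gamma_L}$ are its translates by the characters of $\mu$.

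The character $x$ is faithful on $\mu$. Hence every component contains some $x^k$, together with the sequence $x^{k+j!}$ for large $j$, which converges to it. This proves (i).

For (ii), let $f$ be the ratio of two invertible functions which agree on the given set. Pull it back from a component to the disk. An invertible function on the open disk is bounded, so $f-1$ is bounded. The zeros $z\neq0$ of a nonzero bounded function satisfy $\sum v_p(z)<\infty$. But $f-1$ vanishes at almost all torsion points of $LT$, and the points of each exact order $\pi^n$ contribute $v_p(\pi)$ to this sum. Hence $f=1$.
\end{proof}

\end{document}
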